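\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\FZ}{\mathbb{Z}}
\newcommand{\FC}{\mathbb{C}}
\newcommand{\FP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\im}{Im}

\title{Geography of hyperbolic surfaces with prescribed fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be the fundamental group of a smooth complex projective variety. We show that for a constant $C=C(G)$, every pair of positive integers $(\chi,K^2)$ with
$4\chi+C\sqrt\chi\le K^2\le 9\chi-C\sqrt\chi$
is realized by a Brody hyperbolic surface with ample canonical class and fundamental group $G$.
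The slopes $4$ and $9$ are optimal, and so is the term $\sqrt\chi$ on the left.
The surfaces are covers branched along elliptic curves on a Kummer surface, which is selected by writing an integer as a sum of three coprime squares.
As a special case, we obtain two conjectures of Troncoso and Urz\'ua on Chern slopes.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The Chern numbers of a smooth complex projective surface $S$ are $c_1^2=K_S^2$ and the Euler number $c_2=e(S)$. Noether's formula expresses the Todd genus as
$$
\chi=\chi(\sO_S)=\frac{c_1^2+c_2}{12},
$$
so one may equally work with the pair $(\chi,K^2)$. For a minimal surface of general type, both entries are positive, and the inequalities of Noether and Bogomolov--Miyaoka--Yau read
$$
2\chi-6\le K^2\le 9\chi .
$$
The geography problem asks which pairs occur. Sommese realized every rational slope $c_1^2/c_2$ in $[1/5,3]$ (\cite{So}). By work of Persson and Chen, all pairs in the above range occur, except possibly on finitely many lines parallel to $K^2=9\chi$ (\cite{Pe}, \cite{Ch2}).

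Our concern is the same problem for a fixed fundamental group. For the trivial group, Persson filled the range $K^2\le 8\chi-O(\chi^{2/3})$ (\cite{Pe}), and Chen went up to about $8.75\chi$ (\cite{Ch1}). Roulleau and Urz\'ua proved that the slopes of simply connected surfaces are dense in $[2,3]$ (\cite{RU}).

Call $G$ a \textit{projective group} if it is the fundamental group of a smooth projective variety, or equivalently of a smooth projective surface. For every such $G$, Troncoso and Urz\'ua showed that the slopes of minimal surfaces of general type with group $G$ are dense in $[1,3]$ (\cite{TU}). They conjectured that density persists for surfaces with ample canonical class, and for Brody hyperbolic surfaces. These density statements do not say which individual pairs occur.

In this article we fill the sector $4\chi\le K^2\le9\chi$, up to a square root, for every projective group.

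\begin{thm}[main theorem]\label{main}
For every projective group $G$ there is a constant $C$ with the following property. If $x,y$ are positive integers and
$$
4x+C\sqrt{x}\le y\le 9x-C\sqrt{x},
$$
then there is a Brody hyperbolic smooth projective surface $S$ with $K_S$ ample and
$$
\pi_1(S)\cong G,\qquad \chi(\sO_S)=x,\qquad K_S^2=y .
$$
\end{thm}

The lines $K^2=4\chi$ and $K^2=9\chi$ correspond to $c_1^2/c_2=1/2$ and $3$. Thus both conjectures of \cite{TU} hold, in a stronger form.

\begin{cor}
For every projective group $G$, every rational number in $(1/2,3)$ is the slope of infinitely many Brody hyperbolic surfaces with ample canonical class and fundamental group $G$.
\end{cor}

No larger sector works for all $G$, since Pardini proved $K^2\ge4\chi$ for minimal surfaces of maximal Albanese dimension (\cite{Pa2}). The method of Lu and Zuo (\cite{LZ}) shows that the square root on the left is needed as well.

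\begin{thm}\label{sharp}
A minimal surface of general type with fundamental group $\FZ^6$ satisfies $K^2\ge 4\chi+\frac12\sqrt\chi$.
\end{thm}

We do not know whether some $G$ requires the square root on the right. Our constant $C$ is ineffective, because the proof depends on Siegel's theorem.

Let us describe the construction and its sources. Hirzebruch obtained large Chern slopes from covers of an abelian surface branched along elliptic curves (\cite{Hi}; see also \cite{BHH}). We use a similar arrangement over the Gaussian integers, due to Holzapfel (\cite{Ho}). Roulleau and Urz\'ua worked with arrangements of elliptic curves on a rational surface. We move ours to a Kummer surface by an isogeny, which is encoded in a $2\times2$ Hermitian matrix. The determinant of the matrix counts the singular points of the arrangement, and the trace measures its degree. Prescribing both amounts to writing an integer as a sum of three squares.

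The group $G$ enters through a complete intersection in a product, as in \cite{TU}. A cover branched only along the arrangement would have too large a fundamental group. We remove the excess with three auxiliary curves, whose meridians are central by an argument of Nori and Catanese (\cite{No}, \cite{Ca}). They pass through one marked point on each component of the arrangement, with multiplicities chosen so that no rational or elliptic curve appears in the cover. Finally we reach individual lattice points by Persson's device of double covers with singular branch curves (\cite{Pe}).

The paper is organized as follows. Sec.2 reviews double covers and their fundamental groups. In Sec.3 we construct the arrangements on Kummer surfaces, and in Sec.4 the covers with group $G$. In Sec.5 we impose singularities on the last branch curve. Thm.\ref{main} and Thm.\ref{sharp} are proved in Sec.6.

\begin{center}
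\bf Notations and convention
\end{center}

\begin{itemize}
\item A \textit{surface} is smooth, connected and projective over $\FC$, unless it is given as an image or by an equation.
\item \textit{Hyperbolic} means Brody hyperbolic: every holomorphic map from $\FC$ is constant. If $W$ is hyperbolic and every curve contracted by a generically finite morphism $S\to W$ has geometric genus at least $2$, then $S$ is hyperbolic.
\item A hyperbolic surface of general type contains no rational curve, so its canonical class is ample.
\item A \textit{meridian} of an irreducible curve is a small positive loop around it, joined to the base point. Its conjugacy class is well defined.
\item The pullback of a divisor class to a blow-up keeps its name.
\item From Sec.4 on, constants and the symbols $O$, $\ll$, $\asymp$ depend only on $G$.
\end{itemize}

\section{Classical double covers}

The material of this section is standard. We put it in the form used later.

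\subsection{Meridians}

\begin{lem}[cf. \cite{No}, \cite{Ca}]\label{central}
Let $C$ be a smooth member of a base point free linear system on a surface $X$ which defines a generically finite map. Let $B$ be a curve meeting $C$ transversally. Then $C$ is irreducible, and its meridian is central in $\pi_1(X\setminus(B\cup C))$.
\end{lem}
\begin{proof}
Being nef and big, $C$ is connected. Put $U=X\setminus(B\cup C)$, and take a tubular neighborhood $T\to C$ in which $B\cap T$ is a union of fibers. Then $T\cap U$ is an oriented bundle of punctured discs, so the meridian is central in $\pi_1(T\cap U)$.

For a Zariski general member $C'$ of the system, $\pi_1(C'\cap U)\to\pi_1(U)$ is onto by Bertini's theorem for fundamental groups (\cite[Thm.1.1]{FL}). We may take $C'$ so close to $C$ that it lies in $T$. Hence $\pi_1(T\cap U)\to\pi_1(U)$ is onto.
\end{proof}

\begin{lem}\label{pi1}
Let $g:S\to W$ be a morphism of surfaces which is a finite \'etale Galois cover over the complement $U$ of a curve, with monodromy $\rho:\pi_1(U)\twoheadrightarrow\Phi$. Let $N$ be the kernel of $\pi_1(U)\to\pi_1(W)$. Suppose that $N_0\subset N\cap\ker\rho$ is normal in $\pi_1(U)$ and has trivial image in $\pi_1(S)$, and that $\rho$ induces an isomorphism $N/N_0\cong\Phi$. Then $\pi_1(S)\cong\pi_1(W)$.
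\end{lem}
\begin{proof}
The hypotheses make $\ker\rho/N_0\to\pi_1(W)$ bijective. Since $\ker\rho=\pi_1(g^{-1}U)$, this map factors through a surjection onto $\pi_1(S)$.
\end{proof}

Recall that $N$ is normally generated by the meridians of the components of $W\setminus U$.

\subsection{Three singularities}
We say that an ideal has \textit{type} $1$, $2$ or $3$ at a point if in suitable local analytic coordinates it is
$$
(\xi^6,\eta^6),\qquad(\xi^{12},\eta^{12}),\qquad(\xi^9,\eta^{18})
$$
respectively. To these types we attach the vectors
$$
v_1=(3,8),\qquad v_2=(15,50),\qquad v_3=(16,49).
$$
They generate $\FZ^2$, because $\det(v_1,v_2)=30$ and $\det(v_1,v_3)=19$.

\begin{prop}\label{double}
Let $L$ be a line bundle on a hyperbolic surface $W$. Let $\sJ\subset\sO_W$ be an ideal which has type $i$ at $n_i$ points $(i=1,2,3)$ and is trivial elsewhere. Suppose that $\sJ\otimes L^{2}$ is generated by a space of sections which defines a generically finite rational map. Let $S$ be the minimal resolution of the double cover given by a general section in this space. Then $S$ is hyperbolic, $\pi_1(S)\cong\pi_1(W)$, and
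$$
\left(\chi(\sO_S),K_S^2\right)=\left(2\chi(\sO_W)+\tfrac12L(K_W+L),\ 2(K_W+L)^2\right)-\sum_i n_iv_i .
$$
\end{prop}
\begin{proof}
The branch curve $D$ is smooth where $\sJ$ is trivial. Where $\sJ=(\xi^a,\eta^b)$, its equation is a combination of $\xi^a$ and $\eta^b$ with unit coefficients, which we absorb into the coordinates.

We use the canonical resolution (\cite[III.7, V.22]{BHPV}). There, blowing up a point of multiplicity $2m$ or $2m+1$ of the branch curve lowers $(\chi,K^2)$ by
\begin{equation}\label{drop}
\left(\tfrac12m(m-1),\ 2(m-1)^2\right).
\end{equation}
Types $1$ and $2$ need one blow-up. They contribute $v_1$ and $v_2$, with exceptional curves of genus $2$ and $5$. Type $3$ needs two blow-ups, at multiplicities $9$ and $10$, which contribute $(16,50)$. The exceptional locus consists of a curve of genus $4$ and a rational $(-1)$-curve. Contracting the latter gives $v_3$. This proves the formula and the hyperbolicity.

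The same blow-ups make $\sJ$ invertible. The strict transform of $D$ is then a general member of a base point free system. By Lemma \ref{central}, $D$ is irreducible and its meridian $\gamma$ is central in $\pi_1(W\setminus D)$. Apply Lemma \ref{pi1} with $N=\langle\gamma\rangle$ and $N_0=\langle\gamma^2\rangle$.
\end{proof}

\section{Elliptic curves on a Kummer surface}

\subsection{Sums of three squares}
We need the following result.

\begin{thm}[Blomer--Br\"udern \cite{BB}; see \cite{Bl} for this form]\label{BB}
There is $\theta>0$ with the following property. Every sufficiently large $M\equiv3\pmod{24}$ with $5\nmid M$ has $\gg_\epsilon M^{1/2-\epsilon}$ representations $M=x_1^2+x_2^2+x_3^2$ in which all prime factors of $x_1x_2x_3$ exceed $M^\theta$.
\end{thm}

\begin{cor}\label{coprime}
There is $M_0$ such that every $M\ge M_0$ with $M\equiv3\pmod{120}$ is the sum of the squares of three pairwise coprime integers.
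\end{cor}
\begin{proof}
By symmetry, it suffices to bound the number of representations in which a prime $p>M^\theta$ divides $x_2$ and $x_3$. In such a representation $p^2\mid M-x_1^2$, and each $x_1$ leaves $O(M^\epsilon)$ choices of $(x_2,x_3)$.

If $p\mid M$, the representation is $p$ times a representation of $M/p^2$. There are at most $1/\theta$ such primes, and they contribute $O(M^{1/2-\theta+\epsilon})$.

If $p\nmid M$ and $p\le M^{1/3}$, there are $O(M^{1/2}p^{-2}+1)$ values of $x_1$. These primes contribute $O(M^{1/2-\theta+\epsilon}+M^{1/3+\epsilon})$.

If $p>M^{1/3}$, then $M=x_1^2+jp^2$ with $1\le j\le M^{1/3}$. Each $j$ allows $O(M^\epsilon)$ pairs $(x_1,p)$, so the contribution is $O(M^{1/3+\epsilon})$.

For large $M$, the total is less than the lower bound in Thm.\ref{BB}.
\end{proof}

\begin{defn}
A pair of positive integers $(k,n)$ is \textit{admissible} if
$$
k\equiv10\pmod{60},\qquad n\equiv97\pmod{120},\qquad k^2-n\ge M_0 .
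$$
\end{defn}

For such a pair, $k^2-n\equiv3\pmod{120}$, and every prime factor of $n$ is at least $7$.

\subsection{The Gaussian arrangement}
Let $\Lambda=\FZ[i]^2$ and $A=\FC^2/\Lambda$, with coordinates $(z,w)$. Holzapfel's arrangement is the sum $\Gamma=\Gamma^++\Gamma^-+\Gamma^0$ of eight elliptic curves:
$$
\Gamma^+:\ w=\pm z,\qquad\Gamma^-:\ w=\pm iz,\qquad
\Gamma^0:\ z=\tfrac12,\ \ z=\tfrac i2,\ \ w=\tfrac12,\ \ w=\tfrac i2 .
$$
These curves have six directions $c=(1,0),\,(0,1),\,(1,i^j)$. The singular points of $\Gamma$ are six ordinary quadruple points:
\begin{itemize}
\item[(I)] the points $(0,0)$ and $(\frac{1+i}2,\frac{1+i}2)$, with two branches in $\Gamma^+$ and two in $\Gamma^-$;
\item[(II)] the four points with $z,w\in\{\frac12,\frac i2\}$, with two branches in $\Gamma^0$ and the other two both in $\Gamma^+$ or both in $\Gamma^-$.
\end{itemize}
In particular $\Gamma^2=6\cdot12$. Each of the eight curves is stable under $-1$. The $2$-torsion point $P=(0,\frac{1+i}2)$ does not lie on $\Gamma$.

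\begin{lem}\label{isogeny}
For admissible $(k,n)$ there are a principally polarized abelian surface $(A',\Theta)$ and an isogeny $\alpha:A'\to A$ of degree $n$ such that $\Theta\cdot\alpha^*\Gamma=12k$ and each component of $\Gamma$ has connected preimage.
\end{lem}
\begin{proof}
Write $k^2-n=x_1^2+x_2^2+x_3^2$ as in Cor.\ref{coprime}. The Hermitian matrix
$$
Q=\begin{pmatrix}k+x_1&x_2+ix_3\\x_2-ix_3&k-x_1\end{pmatrix}
$$
has trace $2k$ and determinant $n$. Hence $h(u,u')=\overline{u'}^{\,t}Qu$ is positive definite, and $\im h$ is an integral alternating form on $\Lambda$ with Pfaffian $n$.

Let $p\mid n$ be prime. We claim that $Qc\not\equiv0\pmod p$ for each of the six directions $c$. For $c=(1,0)$ or $(0,1)$, the contrary would give $p\mid x_2$ and $p\mid x_3$. For $c=(1,i^j)$, put $\zeta=i^j(x_2+ix_3)$. The contrary would give
$$
k+x_1+\zeta\equiv k-x_1+\bar\zeta\equiv0\pmod p .
$$
Then $p$ divides $x_1$ and $\im\zeta\in\{\pm x_2,\pm x_3\}$. In both cases coprimality is violated.

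Thus the conditions $h(u,c)\equiv0\pmod p$ define six proper subspaces of $\Lambda/p\Lambda$. As $p\ge7$, they do not cover it. By the Chinese remainder theorem, some $u_0\in\Lambda$ avoids them for all $p\mid n$. Then
$$
\ell:\Lambda\to\FZ/n,\qquad \ell(u)=\im h(u_0,u)
$$
is onto on each $\FZ[i]c$. Put $\Lambda'=\ker\ell$ and $A'=\FC^2/\Lambda'$, and let $\alpha$ be the natural map.

Since $\ell$ is onto, $\im h$ has elementary divisors $(1,n)$. So $\Lambda/n\Lambda$ modulo its radical is a symplectic plane over $\FZ/n$. The image of $u_0$ in this plane is a primitive vector, which generates its own orthogonal complement. Therefore $\im h\equiv0\pmod n$ on $\Lambda'$. The form $h/n$ defines a polarization $\Theta$ of $A'$ with Pfaffian $n^{-2}\cdot n\cdot n=1$.

We have $\Lambda'+\FZ[i]c=\Lambda$. Hence a curve of direction $c$ has connected preimage, of $\Theta$-degree $n\cdot h(c,c)/n=h(c,c)$. These degrees add up to $8k$ on $\Gamma^++\Gamma^-$ and to $4k$ on $\Gamma^0$.
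\end{proof}

\subsection{Passage to the Kummer surface}

\begin{prop}\label{kummer}
For admissible $(k,n)$ there are a K3 surface $X$, a very ample class $L_X$ and a reduced curve $R=R^++R^-+R^0$ on $X$ such that:
\begin{enumerate}
\item $L_X^2$ and $(L_X\cdot R)/k$ are positive absolute constants;
\item the singular points of $R$ are $3888n$ ordinary quadruple points, with branches distributed as in {\rm(I)} or {\rm(II)}, and $R^2=12\cdot3888n$;
\item $R$ has at most $288$ irreducible components;
\item $R^+$, $R^-$ and $R^0$ are divisible by $3$ in $\operatorname{Pic}X$.
\end{enumerate}
\end{prop}
\begin{proof}
Define $\beta:A'\to A$ by $\beta(u)=\alpha(6u)+P$. This map is \'etale of degree $1296n$, commutes with $-1$, and sends all $2$-torsion points to $P$. So $\beta^*\Gamma$ misses these points. It has $8\cdot36$ components, and its $\Theta$-degree is $36\cdot12k$.

Let $\tilde A$ be the blow-up of $A'$ at the sixteen $2$-torsion points, with exceptional curves $N_j$. Let $q:\tilde A\to X=\tilde A/\pm1$ be the quotient map, and define $R^\bullet$ by $q^*R^\bullet=\beta^*\Gamma^\bullet$. Since $q$ is \'etale near $\beta^*\Gamma$, we get (2) and (3).

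Multiplication by $6$ acts on $H^2(A',\FZ)$ as $36$. Hence $2R^\bullet=q_*\beta^*\Gamma^\bullet$ is divisible by $3$ in $H^2(X,\FZ)$, and so is $R^\bullet$. As $\operatorname{Pic}X$ is a primitive sublattice of $H^2(X,\FZ)$, this gives (4).

The class $3\Theta$ is very ample on $A'$, so each $3\Theta-N_j$ is nef on $\tilde A$. By Nakai's criterion, $D=51\Theta-\sum N_j$ is ample. Since $q^*q_*D$ is numerically $2D$, the class $q_*D$ is ample. Then $L_X=3q_*D$ is very ample by Saint-Donat (\cite{SD}). We have $L_X^2=18D^2$ and $L_X\cdot R=3\cdot51\cdot432k$, which is (1).
\end{proof}

\section{Abelian covers with fundamental group $G$}

Fix an admissible pair $(k,n)$, and let $X,L_X,R$ be as in Prop.\ref{kummer}.

\subsection{The base surface}
Choose once and for all a surface $Z_0$ with $\pi_1(Z_0)\cong G$, a hyperbolic surface $Z_1\subset\FP^3$ of degree at least $5$ (\cite{BG}), and a very ample class $L_0$ on $Z_0\times Z_1$. On $Z_0\times Z_1\times X$ put $H=L_0\boxtimes L_X$. Let $Z$ be the intersection of four general members of $|2H|$. As $Z_1$ and $X$ are simply connected, the Lefschetz theorem gives $\pi_1(Z)\cong G$.

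The projections $Z\to Z_1$ and $f:Z\to X$ are finite. Indeed, containing a given subvariety of positive dimension imposes at least three conditions on $|2H|$, while the fibers of either projection depend on two parameters. So each successive general hypersurface lowers the dimension of every fiber. In particular, $Z$ is hyperbolic and of general type.

By Bertini's theorem, $f$ is \'etale over the singular points of $R$, and $B=f^*R$ is smooth elsewhere. Write $B^\bullet=f^*R^\bullet$. The degree $\delta=16L_0^4$ of $f$ is a constant. The curve $B$ has at most $288\delta$ components and $\nu$ quadruple points, where
\begin{equation}\label{nu}
\nu=3888\,\delta n,\qquad B^2=12\nu .
\end{equation}
Since $Z$ is a complete intersection and $X$ is a K3 surface, Prop.\ref{kummer}(1) shows that the following numbers, computed on $Z$, do not depend on $(k,n)$:
\begin{equation}\label{constants}
e(Z),\quad K_Z^2,\quad K_Z\cdot H,\quad H^2,\quad \frac{B\cdot H}{k},\quad\frac{B\cdot K_Z}{k}.
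\end{equation}

\subsection{The cover}
Let $C_0\in|3H|$ be a general curve on $Z$. We will add three more curves $C_1,C_2,C_3$. Assign vectors in $\Phi=(\FZ/3)^3$ as follows:
$$
\begin{array}{c|c|c|c|c|c|c}
B^+&B^-&B^0&C_0&C_1&C_2&C_3\\ \hline
(1,0,0)&(0,1,0)&(1,1,0)&(1,2,0)&(1,0,1)&(0,1,1)&(0,0,1)
\end{array}
$$
Any two of these vectors are linearly independent. The last three, which we call $g_1,g_2,g_3$, form a basis.

On each irreducible component of $B+C_0$, mark a smooth point $p_i$ of $B+C_0$. If the component has vector $g$, define $m_{i1},m_{i2},m_{i3}\in\{1,2,3\}$ by
\begin{equation}\label{mult}
g+m_{i1}g_1+m_{i2}g_2+m_{i3}g_3=0 .
\end{equation}
Let $\tilde Z$ be the blow-up of $Z$ at the quadruple points and the marked points. Denote the exceptional curves by $E_1,\dots,E_\nu$ and $F_i$ respectively.

Put $s=3(288\delta+2)$, so that $s>\sum_im_{ij}$. Each $|H-F_i|$ is base point free. Hence $|sH-\sum_im_{ij}F_i|$ is base point free and defines a generically finite map. For $j=1,2,3$, let $\tilde C_j$ be a general member, and let $C_j\in|sH|$ be its image in $Z$. The preimage of $B+C_0+\dots+C_3$ in $\tilde Z$ has simple normal crossings.

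Let $b_\bullet$ and $\sigma_j$ be equations of $B^\bullet$ and $C_j$. In
\begin{equation}\label{cover}
z_1^3=b_+b_0\,\sigma_0\sigma_1,\qquad z_2^3=b_-b_0\,\sigma_0^2\sigma_2,\qquad z_3^3=\sigma_1\sigma_2\sigma_3
\end{equation}
the right hand sides are sections of cubes of line bundles, by Prop.\ref{kummer}(4). For $z_3$ we take the bundle $sH$. Let $\pi:W\to\tilde Z$ be the normalization of $\tilde Z$ in the field defined by \eqref{cover}. This is a connected Galois cover with group $\Phi$ (cf. \cite{Pa1}).

The monodromy around a curve of the table is its vector. The monodromy around an exceptional curve is the sum of the vectors of the branches through its center. It vanishes for $F_i$ by \eqref{mult}. For $E_l$ it is $(2,2,0)$ in case (I), and $\pm(1,2,0)$ in case (II). So $\pi$ is branched with index $3$ along
$$
\Delta=\tilde B+\tilde C_0+\dots+\tilde C_3+\sum_lE_l ,
$$
and the two vectors at every node of $\Delta$ are independent. Thus $\pi$ has the local form $(\xi^3,\eta)$ over smooth points of $\Delta$, and $(\xi^3,\eta^3)$ over nodes. In particular $W$ is smooth.

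\subsection{Hyperbolicity and fundamental group}

\begin{prop}\label{group}
The surface $W$ is hyperbolic and of general type, and $\pi_1(W)\cong G$.
\end{prop}
\begin{proof}
A curve contracted by $W\to Z$ is a Galois cover of some $E_l$ or $F_i$, and it has ramification index $3$ over at least four points. Since $-2+4\cdot\frac23>0$, its genus is at least $2$. Hence $W$ inherits the first two properties from $Z$.

Let $U=Z\setminus(B\cup C_0\cup\dots\cup C_3)$, and let $N$ be the kernel of $\pi_1(U)\to\pi_1(Z)$. By Lemma \ref{central} on $\tilde Z$, the meridians $\gamma_1,\gamma_2,\gamma_3$ of $C_1,C_2,C_3$ are central in $\pi_1(U)$. A meridian of $F_i$ is a product of meridians of the branches through $p_i$, one for each branch. So it has the form
$$
\phi_i=\mu_i\,\gamma_1^{m_{i1}}\gamma_2^{m_{i2}}\gamma_3^{m_{i3}},
$$
where $\mu_i$ is a meridian of the component of $B+C_0$ containing $p_i$.

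Let $N_0$ be the normal closure of the $\phi_i$ and the $\gamma_j^3$. Every conjugate of these elements lifts to a meridian of a curve in $W$. Hence $N_0$ has trivial monodromy and trivial image in $\pi_1(W)$.

The group $N$ is normally generated by the $\mu_i$ and the $\gamma_j$. Therefore $N/N_0$ is generated by the three central elements $\gamma_j$, and it has order at most $27$. It maps onto $\Phi$, so it is isomorphic to $\Phi$. Lemma \ref{pi1} gives $\pi_1(W)\cong\pi_1(Z)$.
\end{proof}

\subsection{Chern numbers}
Put $D_0=K_Z+(2s+2)H$, and let $H_W$ be the pullback of $H$ to $W$.

\begin{prop}\label{chern}
We have $H_W^2=27H^2$, $K_W\cdot H_W=18\,B\cdot H+O(1)$, and
$$
K_W^2=117\nu+36\,B\cdot D_0+O(1),\qquad\chi(\sO_W)=13\nu+\tfrac92B\cdot D_0+O(1).
$$
\end{prop}
\begin{proof}
There are $O(1)$ marked points. The class $K_W$ is the pullback of
$$
K_{\tilde Z}+\tfrac23\Delta=D_0+\tfrac23B-\sum_lE_l+\sum_ia_iF_i,\qquad a_i=O(1).
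$$
By \eqref{nu} and \eqref{constants}, its square on $\tilde Z$ is $\frac{16}3\nu-\nu+\frac43B\cdot D_0+O(1)$. As $\pi$ has degree $27$, the first three formulas follow.

Stratifying $\tilde Z$ by the number of preimages under $\pi$, we get
$$
\frac{e(W)}{27}=e(\tilde Z)-\frac23\sum_{\Delta'}e(\Delta')+\frac49\,\#\{\text{nodes of }\Delta\},
$$
where $\Delta'$ runs over the components of $\Delta$. We have $e(\tilde Z)=\nu+O(1)$. By adjunction,
$$
e(\tilde B)=-B^2-B\cdot K_Z+12\nu=-B\cdot K_Z ,
$$
so $\sum e(\Delta')=2\nu-B\cdot K_Z+O(1)$. The number of nodes is $4\nu+(3s+3)B\cdot H+O(1)$. Hence $e(W)=39\nu+18\,B\cdot D_0+O(1)$, and Noether's formula gives $\chi(\sO_W)$.
\end{proof}

\section{Double covers with prescribed singularities}

We now apply Prop.\ref{double} to $W$. The branch curve will be pulled back from an intermediate cover $Y$, over which $W$ has degree $9$. Its singular points therefore come in groups of nine, except where $W\to Y$ is totally ramified. The exponents of our three types are multiples of $3$ so that they can also occur at such points.

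\begin{prop}\label{impose}
There is a constant $c_1$ with the following property. Let $t$ and $n_1,n_2,n_3$ be nonnegative integers with $t\ge c_1\sqrt{1+n_1+n_2+n_3}$. Then the hypotheses of Prop.\ref{double} can be met on $W$ with $L=tH_W$ and these $n_i$.
\end{prop}
\begin{proof}
Let $Y$ be the triple cover $z_3^3=\sigma_1\sigma_2\sigma_3$ of $Z$. The pullback $H_Y$ of $(s+1)H$ is very ample, since $H^0((s+1)H)$ and $z_3H^0(H)$ together embed $Y$. We use two kinds of smooth points of $Y$.
\begin{itemize}
\item A point over $U$ has nine preimages in $W$, at which $W\to Y$ is \'etale.
\item A point over $B\cap C_0$ has one preimage, at which $W\to Y$ is given by $(u,w)=(\xi^3,\eta^3)$. There are more than $24$ such points.
\end{itemize}

Write $n_i=9n_i'+n_i''$ with $0\le n_i''\le8$, and put $r=\lceil\sqrt{1+n_1+n_2+n_3}\,\rceil$. Take $r$ general members of $|H_Y|$, so that no three have a common point. Choose $\sum n_i'$ distinct points of the first kind on them, at most $r$ on each. Choose also $\sum n_i''$ distinct points of the second kind. Let $\Sigma$ be the set of all chosen points.

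Define an ideal $\sJ\subset\sO_Y$, trivial outside $\Sigma$, as follows. It has type $i$ at $n_i'$ points of the first kind. It equals
$$
(u^2,w^2),\qquad(u^4,w^4),\qquad(u^3,w^6)
$$
at $n_1''$, $n_2''$, $n_3''$ points of the second kind respectively. Then $\sJ\sO_W$ has type $i$ at exactly $n_i$ points. Moreover $\sJ_p\supset\fm_p^{26}$ for every $p\in Y$.

Given $p\in Y$, there is a section $\tau$ of $(3r+24)H_Y$ which vanishes on $\Sigma\setminus\{p\}$ and not at $p$. To construct it, multiply the equations of those of the $r$ curves that miss $p$. At most $2r+24$ points of $\Sigma\setminus\{p\}$ remain. For each of them, add a hyperplane through it that misses $p$. Complete the degree with further hyperplanes missing $p$.

Sections of $26H_Y$ map onto $\sO_{Y,p}/\fm_p^{27}$. By Nakayama's lemma, those whose germ lies in $\sJ_p$ generate $\sJ_p$. After multiplication by $\tau^{26}$ they lie in $\sJ$ everywhere. Hence $\sJ\otimes\sO_Y(26(3r+25)H_Y)$ is globally generated.

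For suitable $c_1$ we have $2t>26(3r+25)(s+1)$. Then $\sJ\otimes\sO_Y(2tH)$ is globally generated, and its sections define a generically finite map. Their pullbacks to $W$ are as required.
\end{proof}

By \eqref{nu} and \eqref{constants}, there are positive constants $a,b,b',c$ such that
\begin{align*}
I_9&:=26\nu=an,\\
I_8&:=9\,B\cdot(D_0+tH)=(bt+b')k,\\
I_4&:=\tfrac{27}2H^2t^2=ct^2 .
\end{align*}
We use the right hand sides to define $I_9,I_8,I_4$ for real $k,n,t$ too, and we put
$$
I(k,n,t)=\left(I_9+I_8+I_4,\ 9I_9+8I_8+4I_4\right).
$$
For $L=tH_W$ with $t\ge1$, Prop.\ref{chern} gives
\begin{equation}\label{approx}
\left(2\chi(\sO_W)+\tfrac12L(K_W+L),\ 2(K_W+L)^2\right)=I(k,n,t)+O(t).
\end{equation}

Say that $(x,y)\in\FZ^2$ is \textit{realized} if the conclusion of Thm.\ref{main} holds for it. Put $v=v_1+v_2+v_3=(34,107)$.

\begin{cor}\label{criterion}
There is a constant $\kappa\in(0,1)$ with the following property. Let $(k,n)$ be admissible, and let $t,\lambda$ be positive integers with $\lambda\le\kappa t^2$. Then every $(x,y)\in\FZ^2$ with
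$$
\left|(x,y)+\lambda v-I(k,n,t)\right|+t\le\kappa\lambda
$$
is realized.
\end{cor}
\begin{proof}
Let $(x_0,y_0)\in\FZ^2$ be the left side of \eqref{approx}. The vector $(x_0,y_0)-(x,y)-\lambda v$ has size $O(\kappa\lambda)$. Since the $v_i$ generate $\FZ^2$, it is an integral combination of them with coefficients $O(\kappa\lambda)$. For small $\kappa$ we obtain
$$
(x,y)=(x_0,y_0)-\sum_in_iv_i,\qquad0\le n_i\le2\lambda .
$$
Also $1+\sum n_i\le7\kappa t^2$, so Prop.\ref{impose} applies if $\kappa$ is small. By Prop.\ref{double} and Prop.\ref{group}, the resulting surface is hyperbolic, with group $G$ and invariants $(x,y)$. It dominates $W$, so it is of general type, and its canonical class is ample.
\end{proof}

\section{The region of realized pairs}

\subsection{Proof of Thm.\ref{main}}
Let $(x,y)$ satisfy the inequalities of the theorem. They imply $\sqrt x\ge2C/5$, so $x$ is large when $C$ is. For given $\lambda$, the equation $I(k,n,t)=(x,y)+\lambda v$ is equivalent to
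\begin{equation}\label{system}
\begin{split}
5I_9+4I_8&=d_1:=y-4x-29\lambda,\\
I_8+5I_4&=d_2:=9x-y+199\lambda .
\end{split}
\end{equation}
We solve this system in positive real numbers with $k$ large and $n\le k^2/4$. Then we round $t$ up to an integer, and $k$ and $n$ up to their prescribed residue classes. This produces an admissible pair.

\medskip
\textit{Case 1: $9x-y\le x/10$.} Fix a large integer $t$, independent of $C$, and put $\lambda=\lfloor\kappa t^2\rfloor$. Then \eqref{system} is linear in $k$ and $n$. If $C$ is large in terms of $t$, its solution satisfies
$$
\tfrac12C\sqrt x\le I_8\le\tfrac19x,\qquad\tfrac12x\le I_9\le2x .
$$
Thus $n\asymp x$ and $k\gg C\sqrt x/t$, so $n\le k^2/4$ for large $C$. Rounding $k$ and $n$ changes $I$ by $O(t)$. Since $\lambda\asymp t^2$, Cor.\ref{criterion} applies if $t$ was fixed large enough.

\medskip
\textit{Case 2: $9x-y>x/10$.} Fix a large constant $c_2$ and put $\lambda=\lceil c_2\sqrt x\,\rceil$. If $C$ is large in terms of $c_2$, then
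$$
\tfrac12C\sqrt x\le d_1\le5x,\qquad\tfrac1{10}x\le d_2\le6x .
$$
The implied constants below are independent of $c_2$ and $C$.

For $0\le k\le3\sqrt{x/a}$, put $n=k^2/4$, and let $t$ be the positive root of
$$
(bt+b')k+5ct^2=d_2 .
$$
Then $t$ is continuous in $k$, and $t\asymp\sqrt x$. The quantity $5I_9+4I_8$ vanishes at $k=0$ and exceeds $5x$ at the other endpoint. So it equals $d_1$ for some $k$, which solves \eqref{system}. From $d_1=5I_9+4I_8\ll k\sqrt x$ we get $k\gg C$, so $k$ is large.

Rounding $k,n,t$ changes $I$ by $O(\sqrt x)$. The displayed inequality of Cor.\ref{criterion} therefore holds if $c_2$ was fixed large enough. The inequality $\lambda\le\kappa t^2$ holds because $x$ is large. Hence $(x,y)$ is realized, and the main theorem is proved. \qed

\subsection{Proof of Thm.\ref{sharp}}
We use the following result of Lu--Zuo and Barja--Pardini--Stoppino (\cite{LZ}, \cite{BPS}). If a minimal surface of general type has generically finite Albanese map and $K^2<\frac92\chi$, then the Albanese map factors through the quotient by an involution.

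Let $S$ be as in the theorem. Its Albanese image $T$ generates an abelian threefold. Suppose that $T$ is not a surface of general type. By Ueno's theorem (\cite{Ue}), either $T$ or its quotient by an elliptic curve is then a curve of genus at least $2$. So $\pi_1(S)$ maps onto a subgroup of finite index in the fundamental group of such a curve. This is impossible for an abelian group.

It thus suffices to prove the inequality for every minimal surface $S$ whose Albanese image is a surface of general type. We use induction on the degree of the Albanese map. Write $\chi=\chi(\sO_S)\ge1$. If $K_S^2\ge\frac92\chi$, then $K_S^2-4\chi\ge\frac12\chi\ge\frac12\sqrt\chi$.

Otherwise let $S'$ be the minimal model of the quotient by the involution, and put $\chi'=\chi(\sO_{S'})$. The Albanese map of $S'$ has the same image and half the degree. The surface $S$ is birational to a double cover of $S'$ with branch class $2L$. Put $d=K_{S'}\cdot L\ge0$. Apply the canonical resolution, with integers $m_j\ge1$ as in \eqref{drop}. Passing to the minimal model does not lower $K^2$, so the induction hypothesis gives
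$$
K_S^2-4\chi\ \ge\ 2(K_{S'}^2-4\chi')+2d+2\sum_j(m_j-1)\ \ge\ \sqrt{\chi'}+2d .
$$
By the Hodge index theorem, $L^2\le d^2$. Hence
$$
\chi\le2\chi'+\tfrac12(L^2+d)\le2\chi'+d^2 .
$$
It follows that $\frac12\sqrt\chi\le\sqrt{\chi'}+2d$, which completes the induction. \qed

\end{document}
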